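\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\A{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\D{{\mathcal D}}
\newcommand\K{{\mathcal K}}
\newcommand\M{{\mathcal M}}
\newcommand\OO{{\mathcal O}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\W{{\mathbb W}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathfrak P}}
\newcommand\m{{\mathfrak m}}
\newcommand\reg{{\mathrm{reg}}}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sym{Sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
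\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Non-integral powers and the Gelfand--Kirillov conjecture
for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We shall prove that all filtered quantizations of a conical symplectic
singularity have the same skew field of fractions, and that all its
filtered Poisson deformations have the same Poisson field of fractions.
For the quotient of a symplectic vector space by a finite group, this
settles the analogue of the Gelfand--Kirillov conjecture proposed by
Etingof and Ginzburg in 2002. Take sections of minimal slope of ample line
bundles on a $\Q$-factorial terminalization. Conjugation by non-integral
powers of their quantizations is given by finite sums, and it moves the
quantization parameter in any prescribed direction. As a consequence, every
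symplectic reflection algebra is realized by operators of Dunkl type with
coefficients in a Weyl skew field. We shall also determine the skew field
when a symplectic resolution exists.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The subject of this article is the way in which the skew field of fractions
of a quantized algebra depends on the parameters of quantization. The
algebras in one family can be very different. Some are simple, while others
have finite dimensional modules or infinite global dimension. We shall show
that, for symplectic singularities, these differences disappear on passing
to fractions.

The base field is $\C$ unless another is named. We write $Q(A)$ for the
skew field of fractions of an Ore domain $A$. A {\em Weyl skew field} is
the skew field of fractions of a Weyl algebra.

Our method comes from Kuroki's quantization of birational Weyl group
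actions \cite{K}. For a Chevalley generator $f$, the Serre relations turn
$f^nxf^{-n}$ into a finite sum whose length does not depend on $n$. The
integer $n$ can then be replaced by a parameter of the system, and
identities are inherited from the integral case. Non-integral powers of
this kind were used earlier by Iohara and Malikov \cite{IM} and by Mathieu
\cite{M}. We shall take for $f$ a section of a quantized line bundle. There
are no Serre relations here, and the finiteness will come from the choice
of the section.

Sections \ref{sec:sing} and \ref{sec:loc} contain the preparatory material
on symplectic singularities and on filtered domains. In Section
\ref{sec:powers} we shall choose the sections and define their non-integral
powers.

\subsection{Fields of fractions of quantized symplectic singularities}

Section \ref{sec:main} treats an arbitrary conical symplectic singularity.

Gelfand and Kirillov \cite{GK1} conjectured that $Q(U(\mathfrak g))$ is a
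Weyl skew field over a purely transcendental extension of $\C$ for every
algebraic Lie algebra $\mathfrak g$. For semisimple $\mathfrak g$ they
proved this after a finite extension of the center \cite{GK2}, and Premet
\cite{P} showed that the extension cannot be omitted in general. Conze
\cite{Co} proved that the quotients of $U(\mathfrak g)$ by the central
characters all embed in one Weyl algebra and have the same skew field of
fractions as that algebra.

These quotients are the filtered quantizations of the nilpotent cone. For
any conical symplectic singularity $X$, Namikawa \cite{N2} and Losev
\cite{L3} classified the filtered Poisson deformations and the filtered
quantizations. Both are parametrized by a vector space $\PP$ modulo a Weyl
group. Two quantizations whose parameters differ by the Chern class of a
line bundle are related by a bimodule of rank one \cite{BPW,L2}, so their
skew fields are isomorphic. This connects a given parameter with only
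countably many others.

The results of Section \ref{sec:main} are the following.
\begin{enumerate}
\item All filtered quantizations $A$ of $X$ embed in one Noetherian domain
 $B$, with $Q(A)=Q(B)$. In particular $Q(A)$ depends only on $X$
 (Theorem \ref{thm:main}).
\item The field of fractions of every filtered Poisson deformation of $X$
 is Poisson isomorphic to $\C(X)$ (Theorem \ref{thm:main}).
\item If $X$ has a projective symplectic resolution, then $Q(A)$ is the
 skew field of differential operators on $Z\times\C^m$, where $Z$ is the
 component of the $\C^\times$-fixed locus that attracts the general point
 (Theorem \ref{thm:resolution}). For the quiver varieties of quivers
 without loops it is a Weyl skew field (Corollary \ref{cor:quiver}).
\end{enumerate}

\subsection{The conjecture of Etingof and Ginzburg}

Section \ref{sec:SRA} treats quotient singularities.

Let $V$ be a symplectic vector space, $\W$ its Weyl algebra, and $\Gamma$ a
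finite subgroup of $\mathrm{Sp}(V)$. In \cite{EG}, Etingof and Ginzburg
introduced the symplectic reflection algebras $H_{t,c}$ and their spherical
subalgebras $eH_{t,c}e$. Among their open questions is an analogue of the
Gelfand--Kirillov conjecture (statement 17.6$^*$ of \cite{EG}):
\begin{equation}\label{eq:EG}
 Q(eH_{1,c}e)\cong Q(\W)^\Gamma\quad\text{for every parameter $c$}.
\end{equation}

When $\Gamma$ is a complex reflection group acting on
$V=\mathfrak h\oplus\mathfrak h^*$, this follows from the representation by
Dunkl operators \cite{Du,DO,EG}. That representation requires a
$\Gamma$-stable Lagrangian subspace. For wreath products, the spherical
subalgebras are quantum Hamiltonian reductions \cite{EGGO}, and the
right-hand side of \eqref{eq:EG} is a Weyl skew field. The appendix of
Schwarz's paper \cite{S} proves the latter fact and gives a recent account
of the conjecture. We know of no earlier approach to a general $\Gamma$.

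The results of Section \ref{sec:SRA} hold for all $\Gamma$ and all $c$.
\begin{enumerate}
\item The conjecture \eqref{eq:EG} is true. Moreover the Calogero--Moser
 space $\Spec eH_{0,c}e$ is birationally Poisson isomorphic to $V^*/\Gamma$
 (Theorem \ref{thm:EG}).
\item There are operators $D_v=v+(\text{terms of lower degree})$ in
 $Q(\W)\#\Gamma$, for $v\in V$, which together with $\Gamma$ generate a
 copy of $H_{1,c}$. The ring $Q(\W)\#\Gamma$ is its classical ring of
 fractions (Theorem \ref{thm:Dunkl}).
\end{enumerate}
The classification of symplectic reflection groups is not used.

\section{Conical symplectic singularities}\label{sec:sing}

This section fixes the notation and states the results that we take from
the literature. A general reference is \cite{L3}.

\subsection{Quantizations and Poisson deformations}

A {\em conical symplectic singularity} is a normal affine variety $X$ with
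two additional structures. The first is a symplectic form on $X^\reg$ whose
pullback extends to a regular form on a resolution of $X$ \cite{Be}. The
second is a grading $\C[X]=\bigoplus_{n\geq0}\C[X]_n$ with $\C[X]_0=\C$,
for which the Poisson bracket has degree $-d<0$. We identify gradings with
actions of $\C^\times$ and also call degrees {\em weights}.

A {\em filtered quantization} of $X$ is a filtered algebra
$A=\bigcup_{n\geq0}F_nA$ with $[F_mA,F_nA]\subset F_{m+n-d}A$, together with
an isomorphism $\gr A\cong\C[X]$ of graded Poisson algebras. A {\em filtered
Poisson deformation} is defined in the same way, with a commutative Poisson
algebra and its bracket in place of $A$ and the commutator. Isomorphisms of
such objects are required to induce the identity on $\C[X]$.

\subsection{$\Q$-factorial terminalizations}

By \cite{BCHM} there is a crepant projective birational morphism
$\pi:Y\to X$ with $Y$ $\Q$-factorial and terminal. Fix one and set
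$\PP=H^2(Y^\reg,\C)$. We need the following facts
\cite{N1,N2,N3}; see also \cite{LMM}.
\begin{itemize}
\item[(Y1)] The action of $\C^\times$ lifts to $Y$. The variety $Y^\reg$ is
 symplectic, and its complement in $Y$ has codimension at least $4$.
\item[(Y2)] The first Chern class gives an isomorphism
 $\Pic(Y)\otimes_\Z\C\cong\PP$.
\end{itemize}

We have $\C[Y]=\C[X]$. Every line bundle on $Y$ admits a
$\C^\times$-linearization, and we always assume that one has been chosen.
The canonical class of $Y$ is trivial, so the Kawamata--Viehweg theorem
gives
\begin{equation}\label{eq:KV}
 H^j(Y,L^n)=0\quad\text{for $L$ ample, $n\geq0$, $j>0$}.
\end{equation}
Since $Y$ is Cohen--Macaulay, (Y1) implies that, for every open subset $U$
and every line bundle $L$,
\begin{equation}\label{eq:depth}
 H^j(U\cap Y^\reg,L)=H^j(U,L)\quad\text{for $j\leq2$}.
\end{equation}

\subsection{Deformations of line bundles}

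Set $S=\C[\PP][\hbar]$, where $\PP^*$ and $\hbar$ have weight $d$, and let
$\m$ be the ideal generated by $\PP^*$ and $\hbar$. By a {\em free graded
module} we mean a graded $S$-module with a homogeneous basis whose weights
are bounded below. The basis may be infinite. By the graded Nakayama lemma,
a graded homomorphism between free graded modules is injective (resp.\
bijective) if it is so modulo $\m$.

Let $L$ be a line bundle on $Y$. A {\em deformation} of $L$ is a sheaf of
$S$-modules $\M=\varprojlim\M/\m^k\M$ on $Y^\reg$, with a pro-rational action
of $\C^\times$, such that $\M/\m^k\M$ is flat over $S/\m^k$ for all $k$ and
$\M/\m\M=L|_{Y^\reg}$. For a $\C^\times$-stable open subset $U$ of $Y$, we
denote by $\M[U]$ the direct sum of the weight spaces of
$\M(U\cap Y^\reg)$.

\begin{lemma}\label{lem:sections}
Assume that $H^1(U,L)=0$ and that the weights of $H^0(U,L)$ are bounded
below. Then $\M[U]$ is a free graded module and
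$\M[U]/\m\M[U]=H^0(U,L)$.
\end{lemma}

\begin{proof}
Flatness gives exact sequences
\[
 0\to(\m^k/\m^{k+1})\otimes L\to\M/\m^{k+1}\M\to\M/\m^k\M\to0.
\]
By \eqref{eq:depth} they remain exact on sections over $U\cap Y^\reg$. So a
homogeneous basis of $H^0(U,L)$ lifts to homogeneous sections of $\M$. By
induction on $k$, the lifts form an $S/\m^k$-basis of the sections of
$\M/\m^k\M$. A fixed weight does not occur in $\m^k\otimes H^0(U,L)$ when
$k$ is large. Hence the lifts form an $S$-basis of $\M[U]$.
\end{proof}

Let $p:S\to\F$ be a $\C$-algebra homomorphism to a field, and let $N$ be a
free graded module. Set $N_p=N\otimes_S\F$, and let $F_nN_p$ be the
$\F$-span of the images of the homogeneous elements of weight at most $n$.
The basis elements of weight at most $n$ give a basis of $F_nN_p$.
Therefore, functorially in $N$,
\begin{equation}\label{eq:gr}
 \gr N_p=\F\otimes(N/\m N).
\end{equation}
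When $p$ is the evaluation at $(\lambda,t)\in\PP\times\C$, we write
$N_{\lambda,t}$ for $N_p$.

\subsection{The universal quantization}

Let $Y'$ be a smooth symplectic variety with an action of $\C^\times$ for
which the bracket has weight $-d$. A {\em graded formal quantization} of
$Y'$ is an equivariant sheaf of flat and complete $\C[[\hbar]]$-algebras,
with $\hbar$ of weight $d$, whose reduction modulo $\hbar$ is the Poisson
sheaf $\OO_{Y'}$. The bracket on the reduction is the one induced by
$\hbar^{-1}[\ ,\ ]$.

\begin{theorem}[\cite{BK}, Section 2 of \cite{L1}]\label{thm:period}
A graded formal quantization of $Y'$ has a {\em period} in $H^2(Y',\C)$,
compatible with restriction to stable open subsets. Assume that
$H^1(Y',\OO)=H^2(Y',\OO)=0$. Then the period determines the quantization up
to equivariant isomorphism. It is zero if the quantization has an
equivariant anti-involution that sends $\hbar$ to $-\hbar$ and is the
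identity modulo $\hbar$.
\end{theorem}

\begin{theorem}\label{thm:universal}
There is a sheaf $\D$ of $S$-algebras on $Y^\reg$ which deforms $\OO_Y$, is
commutative modulo $\hbar$, and has the following properties.
\begin{enumerate}
\item {\upshape(\cite{BK,L1,L3})} The quotient $\D/\PP^*\D$ is the graded
 formal quantization of $Y^\reg$ with period zero.
\item {\upshape(Section 5.1 of \cite{BPW}; \cite{L2,LMM})} For every line
 bundle $L$ on $Y$ there is an equivariant $\D$-bimodule $\M_L$, locally
 free of rank one on either side, which deforms $L$ and satisfies
 \begin{equation}\label{eq:bimodule}
  m\hbar=\hbar m,\qquad ma-am\in\hbar\M_L,\qquad
  mz-zm=\hbar\langle z,c_1(L)\rangle m
 \end{equation}
 for $m\in\M_L$, $a\in\D$, and $z\in\PP^*$.
\item {\upshape(\cite{N2}, Sections 2 and 3 of \cite{L3})} Set $\A=\D[Y]$.
 Up to isomorphism, the filtered quantizations of $X$ are the algebras
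 $\A_{\lambda,1}$, and the filtered Poisson deformations of $X$ are the
 algebras $\A_{\lambda,0}$, where $\lambda\in\PP$.
\end{enumerate}
\end{theorem}

The sheaf $\D$ is the canonical quantization of the universal deformation
of $Y^\reg$, and the $\M_L$ are the translation bimodules. The sign in the
last formula of \eqref{eq:bimodule} depends on conventions and plays no
role below. The Poisson bracket of $\A_{\lambda,0}$ is induced by
$\hbar^{-1}[\ ,\ ]$. By \eqref{eq:KV} and Lemma \ref{lem:sections}, $\A$ is
a free graded module with $\A/\m\A=\C[X]$.

\section{Localizations of filtered domains}\label{sec:loc}

Let $A=\bigcup_{n\geq0}F_nA$ be a filtered algebra over a field $\F$ such
that $\gr A$ is a finitely generated commutative domain. Then $A$ is a
Noetherian domain, so $Q(A)$ exists. Filtrations of $A$-modules are assumed
to be exhaustive and, before localization, bounded below.

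\subsection{A growth criterion for torsion}

The next lemma is a standard dimension count. It holds for left and for
right modules.

\begin{lemma}\label{lem:torsion}
Assume that $F_0A=\F$. Let $N$ be a filtered $A$-module such that $\gr N$
is a finitely generated torsion module over $\gr A$. Then every element of
$N$ is killed by a non-zero element of $A$.
\end{lemma}

\begin{proof}
Let $\nu$ be the Krull dimension of $\gr A$. There is $C>0$ such that
$\dim F_nA\geq Cn^\nu$ for large $n$, whereas $\dim F_nN=O(n^{\nu-1})$. For
$x\in F_kN$, the map $F_nA\to F_{n+k}N$ given by the action on $x$
therefore has a non-zero kernel when $n$ is large.
\end{proof}

\subsection{Degrees and symbols of fractions}\label{sec:symbols}

Let $M$ be a filtered right $A$-module with $\gr M$ torsion-free. For
non-zero $m\in M$, denote its degree by $\deg m$ and its symbol by
$\bar m\in\gr M$. Then $\overline{ma}=\bar m\bar a$ for non-zero $a\in A$.
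In particular $M$ embeds in $M\otimes_AQ(A)$. We set
\[
 \deg(ma^{-1})=\deg m-\deg a,\qquad \overline{ma^{-1}}=\bar m/\bar a.
\]
Any two fractions have a common denominator. It follows that these
definitions are unambiguous and give a $\Z$-filtration of
$M\otimes_AQ(A)$. Its associated graded module is the localization of
$\gr M$ at the non-zero homogeneous elements of $\gr A$. Taking $M=A$, we
obtain degrees and symbols on $Q(A)$.

\section{Non-integral powers}\label{sec:powers}

\subsection{Sections of minimal slope}\label{sec:slope}

For a section $\varphi$ of a line bundle on $Y$, let $Y_\varphi$ be the open
set where $\varphi$ does not vanish.

\begin{lemma}\label{lem:slope}
Let $L$ be an ample line bundle on $Y$. There are $n>0$ and a non-zero
homogeneous section $\varphi\in H^0(Y,L^n)$ such that $Y_\varphi$ is affine
and $\C[Y_\varphi]$ has no negative weights.
\end{lemma}

\begin{proof}
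The algebra $R=\bigoplus_{n\geq0}H^0(Y,L^n)$ is finitely generated over
$R_0=\C[X]$, and $Y=\Proj R$. Choose finitely many non-zero generators
$\psi_j\in R_{n_j}$ with $n_j>0$, homogeneous of weights $w_j$. Let
$\varphi$ be one for which the slope $w_j/n_j$ takes its smallest value
$\mu$, and say $\varphi\in R_n$. Since $R_0$ has no negative weights, all
weights of $R_{kn}$ are at least $kn\mu$, which is the weight of
$\varphi^k$. The lemma follows because $Y_\varphi$ is affine with coordinate
ring $\bigcup_kR_{kn}\varphi^{-k}$.
\end{proof}

Set $r=\dim\PP$. Every line bundle is a quotient of two ample ones. So by
(Y2) there are ample line bundles $L_1,\ldots,L_r$ whose Chern classes form
a basis of $\PP$. After replacing them by powers, we have sections
$\varphi_i\in H^0(Y,L_i)$ as in Lemma \ref{lem:slope}. We shift the
linearizations so that each $\varphi_i$ has weight $0$. From now on we set
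\[
 L=L_1\otimes\cdots\otimes L_r,\qquad
 \varphi=\varphi_1\cdots\varphi_r,\qquad
 U=Y_\varphi=\bigcap_iY_{\varphi_i}.
\]
(If $r=0$, then $\OO_Y$ is ample and $U=Y=X$.) Since $Y$ is separated, $U$
is affine and $\C[U]$ is generated by the algebras $\C[Y_{\varphi_i}]$.
Thus
\begin{equation}\label{eq:positive}
 \C[U]=\bigoplus_{n\geq0}\C[U]_n,\qquad H^0(U,L_i)=\C[U]\varphi_i.
\end{equation}

Define $\B=\D[U]$. By Lemma \ref{lem:sections} it is a free graded module
with $\B/\m\B=\C[U]$. In particular $\B$ has no negative weights.
Restriction of sections embeds $\A$ in $\B$.

\begin{remark}
By \eqref{eq:positive}, the action of $\C^\times$ contracts $U$ onto
$U^{\C^\times}=\Spec\C[U]_0$. When $Y$ is smooth, $U$ is thus an open part
of the dense stratum of the Bia{\l}ynicki-Birula decomposition \cite{BB}.
\end{remark}

\subsection{Non-integral power of a quantized section}

Let $x_1,\ldots,x_r$ be the basis of $\PP^*$ dual to
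$c_1(L_1),\ldots,c_1(L_r)$. By Lemma \ref{lem:sections}, $\varphi_i$ has a
lift $f_i\in\M_{L_i}[U]$ of weight $0$. The map $b\mapsto bf_i$ from $\B$ to
$\M_{L_i}[U]$ is bijective modulo $\m$, hence bijective. So the formula
\[
 f_ib=\sigma_i(b)f_i\quad\text{for $b\in\B$}
\]
defines a graded $\C[\hbar]$-algebra endomorphism $\sigma_i$ of $\B$, the
conjugation by $f_i$. From \eqref{eq:bimodule} we get
\[
 \sigma_i\equiv1\pmod\hbar,\qquad \sigma_i(x_j)=x_j+\delta_{ij}\hbar.
\]
Set $\partial_i=\hbar^{-1}(\sigma_i-1)$. This operator lowers weights by
$d$. Since $\B$ has no negative weights, $\partial_i$ is locally nilpotent.
This is our substitute for the Serre relations.

Let $\tau$ be a central indeterminate of weight $d$. We define
$\gamma(f_i^{\tau/\hbar}):\B\to\B[\tau]$ by the finite sum
\begin{equation}\label{eq:power}
 \gamma(f_i^{\tau/\hbar})(b)
 =\sum_{k\geq0}\frac{\tau(\tau-\hbar)\cdots(\tau-(k-1)\hbar)}{k!}\,
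  \partial_i^k(b).
\end{equation}

\begin{lemma}\label{lem:power}
The map $\gamma(f_i^{\tau/\hbar})$ is a homomorphism of graded
$\C[\hbar]$-algebras. It is the identity modulo $\tau$, and it sends $x_j$
to $x_j+\delta_{ij}\tau$.
\end{lemma}

\begin{proof}
Only the multiplicativity needs an argument. Write $\gamma$ for the map. At
$\tau=n\hbar$ with $n\in\Z_{\geq0}$, the sum \eqref{eq:power} equals
$(1+\hbar\partial_i)^n(b)=\sigma_i^n(b)$. Hence, for $b,b'\in\B$, the
polynomial $\gamma(bb')-\gamma(b)\gamma(b')=\sum_kb_k\tau^k$ satisfies
$\sum_kn^k\hbar^kb_k=0$ for all $n\geq0$. This forces $\hbar^kb_k=0$ for all
$k$. Since $\B$ is free over $S$, all $b_k$ vanish.
\end{proof}

\begin{remark}
In the tensor algebra of the bimodule we have
$\partial_i^k(b)f_i^k=\hbar^{-k}\ad(f_i)^k(b)$. So \eqref{eq:power} is the
formula for $f_i^{\tau/\hbar}bf_i^{-\tau/\hbar}$ in Section 4.1 of \cite{K},
with a quantized section in place of a Chevalley generator.
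\end{remark}

\section{Fields of fractions of quantized symplectic singularities}
\label{sec:main}

We keep the notation of Section \ref{sec:powers}. We shall show first that
$\B$ does not depend on the parameters, and then that $\A$ and $\B$ have the
same fractions at every value of the parameters.

\subsection{Removal of the parameters}

Set $\B^\circ=\B/(x_1,\ldots,x_r)$. It is a graded algebra, free over
$\C[\hbar]$, with $\B^\circ/\hbar\B^\circ=\C[U]$.

\begin{lemma}\label{lem:trivial}
There is an isomorphism $\Phi:\B\to\B^\circ\otimes\C[\PP]$ of graded
$S$-algebras which is the identity of $\C[U]$ modulo $\m$.
\end{lemma}

\begin{proof}
Take central indeterminates $\tau_1,\ldots,\tau_r$ of weight $d$. Extend
each $\gamma(f_i^{\tau_i/\hbar})$ to an endomorphism of
$\B[\tau_1,\ldots,\tau_r]$ that fixes all $\tau_j$. Let $\Phi(b)$ be the
image in $\B^\circ[\tau_1,\ldots,\tau_r]$ of
\[
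 \gamma(f_1^{\tau_1/\hbar})\circ\cdots\circ\gamma(f_r^{\tau_r/\hbar})(b).
\]
By Lemma \ref{lem:power}, $\Phi$ is a homomorphism of graded
$\C[\hbar]$-algebras with $\Phi(x_i)=\tau_i$. We identify $\tau_i$ with
$x_i\in\C[\PP]$. Then $\Phi$ is an $S$-linear map of free graded modules,
and it is the identity modulo $\m$. Hence it is bijective.
\end{proof}

\subsection{Independence of the parameters}

For $p:S\to\F$, formula \eqref{eq:gr} gives $\gr\A_p=\F\otimes\C[X]$ and
$\gr\B_p=\F\otimes\C[U]$. So $\A_p\subset\B_p$ are Noetherian domains.

\begin{lemma}\label{lem:birational}
We have $Q(\A_p)=Q(\B_p)$ for every $p:S\to\F$.
\end{lemma}

\begin{proof}
Let $\M^n$ be the $n$-th tensor power of $\M_L$ over $\D$. As a left module
it is a deformation of $L^n$. By \eqref{eq:KV} and \eqref{eq:positive},
Lemma \ref{lem:sections} applies to $\M^n$ over $Y$ and over $U$. In
particular $\varphi$ has a lift $f\in\M_L[Y]$ of weight $0$. Reduction
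modulo $\m$ shows that $b\mapsto bf^{\otimes n}$ is a bijection
$\B\to\M^n[U]$, and that $\M^n[Y]\to\M^n[U]$ is injective. Set
\[
 N^n=\{\,b\in\B\mid bf^{\otimes n}\in\M^n[Y]\,\}.
\]
This is a left $\A$-submodule of $\B$ and a free graded module, with
\[
 N^n/\m N^n=H^0(Y,L^n)\varphi^{-n}\subset\C[U].
\]
Since $f$ is a global section, $\A=N^0\subset N^1\subset\cdots$. The union
maps onto $\C[U]$, so it equals $\B$ by the graded Nakayama lemma.

By \eqref{eq:gr}, the maps $\A_p\to N^n_p\to\B_p$ are injective on the
associated graded spaces. Hence they are injective and preserve degrees,
and
\[
 \gr(N^n_p/\A_p)=\F\otimes\bigl(H^0(Y,L^n)\varphi^{-n}/\C[X]\bigr).
\]
As $\pi$ is proper and birational, $H^0(Y,L^n)$ is a finitely generated
$\C[X]$-module of rank one. So the right-hand side is a finitely generated
torsion module. Now every $b\in\B_p$ lies in some $N^n_p$. By Lemma
\ref{lem:torsion} there is a non-zero $a\in\A_p$ with $ab\in\A_p$. Thus
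$b\in Q(\A_p)$.
\end{proof}

Set $B=\B^\circ/(\hbar-1)$. It is a filtered Noetherian domain with
$\gr B=\C[U]$.

\begin{theorem}[independence of the parameters]\label{thm:main}
Let $X$ be a conical symplectic singularity.
\begin{enumerate}
\item Every filtered quantization $A$ of $X$ has a filtered embedding
 $A\to B$ which induces the restriction $\C[X]\to\C[U]$ on the associated
 graded algebras, and for which $Q(A)=Q(B)$.
\item For any two filtered quantizations $A$ and $A'$ of $X$, there is an
 isomorphism $Q(A)\cong Q(A')$ that preserves degrees and symbols.
\item For every filtered Poisson deformation $A$ of $X$, there is a Poisson
 isomorphism $Q(A)\cong\C(X)$ that preserves degrees and symbols.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:universal} (3) we may assume that $A=\A_{\lambda,t}$,
with $t=1$ in (1) and (2), and $t=0$ in (3). The isomorphism $\Phi$
specializes to filtered isomorphisms
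\[
 \B_{\lambda,1}\cong B,\qquad \B_{\lambda,0}\cong\C[U],
\]
which are the identity on the associated graded algebras. The second is
Poisson, because the brackets on both sides are induced by
$\hbar^{-1}[\ ,\ ]$. Compose them with the inclusion
$\A_{\lambda,t}\subset\B_{\lambda,t}$ and apply Lemma
\ref{lem:birational}. This gives (1), and also the isomorphism in (3),
since $\C(U)=\C(X)$. The embeddings preserve the degrees and symbols of the
elements of $A$, and hence those of their fractions. This completes (3) and
shows that (1) implies (2).
\end{proof}

\begin{cor}\label{cor:generic}
Set $\A_\PP=\A/(\hbar-1)$. For every filtered quantization $A$ of $X$ there
is a $\C(\PP)$-linear isomorphism $Q(\A_\PP)\cong Q(A\otimes\C[\PP])$.
\end{cor}

\begin{proof}
Let $A=\A_{\lambda,1}$ and $\F=\C(\PP)$. Consider the two maps $p:S\to\F$
with $p(\hbar)=1$ that are given on $\C[\PP]$ by the inclusion and by the
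evaluation at $\lambda$. For both we have $\B_p\cong B\otimes\F$ by Lemma
\ref{lem:trivial}. By Lemma \ref{lem:birational}, both skew fields in the
statement are isomorphic to $Q(B\otimes\F)$.
\end{proof}

\begin{example}[the nilpotent cone]
Let $Y$ be the cotangent bundle of a full flag variety, with $\C^\times$
dilating the fibers. We can take for $\varphi_i$ the pullbacks of highest
weight sections. Then $U$ is the cotangent bundle of the big cell and $B$
is a Weyl algebra. In this case Theorem \ref{thm:main} (1) is the theorem
of Conze \cite{Co}, and Corollary \ref{cor:generic} is that of Gelfand and
Kirillov \cite{GK2}.
\end{example}

\begin{remark}
The Namikawa Weyl group acts on $\A_\PP$, compatibly with its action on
$\PP$ \cite{L3}. By Corollary \ref{cor:generic} it acts on
$Q(A\otimes\C[\PP])$. So every conical symplectic singularity gives a
quantized birational Weyl group action on a product of dependent variables
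and parameters, of the kind studied in \cite{K}.
\end{remark}

\begin{remark}
It is well known from \cite{BK} that two formal quantizations become
isomorphic on a smooth affine open set on which their periods agree. On an
open set with negative weights, the isomorphism involves infinite series in
$\hbar$ and compares only microlocal completions. The additional points
here are that no completion is needed on the set $U$ of Section
\ref{sec:slope}, and that the algebra attached to $U$ consists of fractions
of global sections.
\end{remark}

\subsection{Symplectic resolutions}

In this subsection $Y$ is assumed to be smooth. Let $Z$ be the connected
component of $Y^{\C^\times}$ that contains $U^{\C^\times}=\Spec\C[U]_0$ as an
open subset. It is the component that attracts the general point of $Y$.
We need a graded form of the Darboux theorem. Its case $d=1$ is well known.

\begin{lemma}\label{lem:Darboux}
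Let $R=\bigoplus_{n\geq0}R_n$ be the coordinate ring of a smooth
irreducible affine symplectic variety, with bracket of weight $-d$. After
inverting a non-zero element of $R_0$, there is an isomorphism of graded
Poisson algebras
\[
 R\cong\C[T^*\Spec R_0]\otimes\C[u_1,v_1,\ldots,u_m,v_m].
\]
Here vector fields on $\Spec R_0$ have weight $d$, and the $u_k,v_k$ are
Darboux coordinates of positive weights.
\end{lemma}

\begin{proof}
We use induction on $\dim R$. If $R=R_0$, then the bracket is zero and
$R=\C$. Otherwise let $j>0$ be minimal with $R_j\ne0$. The fixed locus
$\Spec R_0$ is smooth. At a point $y$ of it, the cotangent space of
$\Spec R$ is a sum of weight spaces $T_n$ with $n\geq0$, and the bracket
pairs $T_n$ perfectly with $T_{d-n}$. The space $T_j$ is the fiber at $y$ of
the non-zero torsion-free $R_0$-module $R_j$. Hence $T_j\neq0$ and
$j\leq d$.

Assume that $j<d$. There are $u\in R_j$ and $v\in R_{d-j}$ such that
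$g=\{v,u\}\in R_0$ is non-zero. For reasons of weight, $u$ and $v$ commute
with $R_0$. Inverting $g$ and replacing $v$ by $v/g$, we get $\{v,u\}=1$.
The derivations $\{u,\cdot\}$ and $\{v,\cdot\}$ commute, and they are
locally nilpotent because their weights are negative. By Taylor's formula
$R=R'\otimes\C[u,v]$, where $R'$ is their joint kernel. We have $R'_0=R_0$,
and the induction hypothesis applies to $R'$.

Assume that $j=d$. Then only $T_0$ and $T_d$ occur, at every $y$. So $R$ is
generated by $R_0$ and $R_d$, and $\dim R=2\dim R_0$. The map
$R_d\to\Der R_0$, $\xi\mapsto\{\xi,\cdot\}$, is $R_0$-linear and preserves
brackets. It is bijective on all fibers and its target is projective, so it
is bijective. Its inverse extends to a Poisson surjection
$\Sym_{R_0}\Der R_0\to R$. This is an isomorphism, because the two rings are
domains of the same dimension.
\end{proof}

For a smooth irreducible variety $Z'$, let $Q\mathrm{Diff}(Z')$ be the skew
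field of fractions of the ring of differential operators on a non-empty
affine open subset. It depends only on the field $\C(Z')$.

\begin{theorem}\label{thm:resolution}
Assume that $Y$ is smooth, and set $m=\frac12\dim X-\dim Z$. Then $m\geq0$,
and
\[
 Q(A)\cong Q\mathrm{Diff}(Z\times\C^m)
\]
for every filtered quantization $A$ of $X$. In particular $Q(A)$ is a Weyl
skew field if $Z\times\C^m$ is rational. If $d=1$, then $m=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:Darboux} there is a non-zero $g\in\C[U]_0$ such that
$U'=U_g$ is isomorphic to $T^*Z'\times\C^{2m}$, with $Z'$ affine and open in
$Z$. We may assume that $Z'$ has a volume form. The weights of $u_k$ and
$v_k$ are positive with sum $d$, so $m=0$ if $d=1$.

Set $B'=\D[U']_{0,1}$. Then $\gr B'=\C[U][g^{-1}]$, and $g\in F_0B$ is
invertible in $F_0B'$. Induction on the degree gives
$B'=\bigcup_ng^{-n}B$. Hence $Q(B')=Q(B)\cong Q(A)$.

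The $\hbar$-differential operators on $Z'\times\C^m$ give a graded formal
quantization of $U'$. It has an anti-involution that sends $\hbar$ to
$-\hbar$, fixes $\C[Z']$, $u_k$, and $v_k$, and sends a vector field $\xi$
on $Z'$ to $\xi+\hbar\operatorname{div}\xi$. By Theorem \ref{thm:period}
its period is zero, so it is isomorphic to the restriction of
$\D/\PP^*\D$. Take the sum of the weight spaces in the sections over $U'$
and set $\hbar=1$. We find that $B'$ is the ring of differential operators
on $Z'\times\C^m$.
\end{proof}

Consider a finite graph without loops and a non-empty smooth quiver variety
$Y=\mathfrak M(\mathbf v,\mathbf w)$ of Nakajima \cite{Na1,Na2}. It is a
projective symplectic resolution of $X=\Spec\C[Y]$ (see Section 2 of
\cite{BL}). Choose an orientation without oriented cycles. Give weight $0$
to its arrows and to the maps out of the framing spaces, and weight $1$ to
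the opposite maps. Then $X$ is conical with $d=1$. Its filtered
quantizations are the quantized quiver varieties of \cite{BL}.

\begin{cor}\label{cor:quiver}
For a graph without loops, the skew field of fractions of every quantized
quiver variety is a Weyl skew field.
\end{cor}

\begin{proof}
The fixed locus lies in Nakajima's Lagrangian subvariety
$\mathfrak L(\mathbf v,\mathbf w)$, the fiber over the origin \cite{Na1}.
Since $m=0$, the variety $Z$ is an irreducible component of it. So it is
enough to show that every such component is rational. For $\mathbf v=0$ it
is a point. Otherwise there is a vertex $k$ at which the incoming maps have
a cokernel of dimension $n>0$ at the general point of the component. By
Sections 4 and 10 of \cite{Na2}, the component is then birational to the
bundle of $n$-planes in a vector bundle over an open part of a component of
$\mathfrak L(\mathbf v-n\alpha_k,\mathbf w)$. Induction on $\mathbf v$
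finishes the proof.
\end{proof}

\section{Symplectic reflection algebras}\label{sec:SRA}

Let $(V,\omega)$ be a symplectic vector space and $\Gamma$ a finite subgroup
of $\mathrm{Sp}(V)$. An element $s\in\Gamma$ is a {\em symplectic
reflection} if $1-s$ has rank $2$. Let $\omega_s$ be the form that equals
$\omega$ on the image of $1-s$ and has the kernel of $1-s$ as its radical.
Let $c$ be a conjugation invariant function on the set of symplectic
reflections. The algebra $H_{t,c}$ is the quotient of $TV\#\Gamma$ by the
relations
\[
 [u,v]=t\,\omega(u,v)+\sum_sc(s)\,\omega_s(u,v)\,s
 \quad\text{for $u,v\in V$}.
\]
After rescaling we may assume that $t\in\{0,1\}$. We filter $H_{t,c}$ by
$\deg V=1$ and $\deg\Gamma=0$. Then $\gr H_{t,c}=\Sym V\#\Gamma$ by Theorem
1.3 of \cite{EG}. We have $H_{t,0}=\W_t\#\Gamma$, where $\W_1=\W$ is the
Weyl algebra and $\W_0=\Sym V$.

\subsection{Spherical subalgebras}

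Set $e=|\Gamma|^{-1}\sum_{g\in\Gamma}g$. The variety $X=V^*/\Gamma$ is a
conical symplectic singularity with $d=2$ (Proposition 2.4 of \cite{Be}).
The algebra $eH_{1,c}e$ is a filtered quantization of $X$. The algebra
$eH_{0,c}e$ is commutative, and with the bracket obtained by deforming $t$
it is a filtered Poisson deformation of $X$. For these facts see Sections 1
and 2 of \cite{EG}, and also \cite{L3}.

\begin{theorem}[the conjecture of Etingof and Ginzburg]\label{thm:EG}
For every finite $\Gamma\subset\mathrm{Sp}(V)$, every $c$, and
$t\in\{0,1\}$, there is an isomorphism
\[
 Q(eH_{t,c}e)\cong Q(\W_t)^\Gamma
\]
that preserves degrees and symbols. For $t=0$ it is a Poisson isomorphism.
\end{theorem}

\begin{proof}
Theorem \ref{thm:main} gives such an isomorphism onto
$\K=Q(\W_t^\Gamma)$. It remains to recall why $\K=Q(\W_t)^\Gamma$. The right
$\K$-subspace $\W_t\K$ of $Q(\W_t)$ is finite dimensional. Left
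multiplication by a non-zero element of $\W_t$ is injective on it, hence
bijective. Therefore
\begin{equation}\label{eq:WK}
 Q(\W_t)=\W_t\K=\W_t\otimes_{\W_t^\Gamma}\K.
\end{equation}
Taking invariants completes the proof.
\end{proof}

\subsection{Operators of Dunkl type}

\begin{theorem}\label{thm:Dunkl}
For every finite $\Gamma\subset\mathrm{Sp}(V)$, every $c$, and
$t\in\{0,1\}$, there is an injective algebra homomorphism
$H_{t,c}\to Q(\W_t)\#\Gamma$ which is the identity on $\Gamma$ and sends
$v\in V$ to an element of the form
\[
 D_v=v+\sum_{g\in\Gamma}a_g(v)\,g,\qquad
 a_g(v)\in Q(\W_t),\quad \deg a_g(v)\leq0.
\]
It identifies $Q(\W_t)\#\Gamma$ with the classical right ring of fractions
of $H_{t,c}$.
\end{theorem}

\begin{proof}
Write $H=H_{t,c}$, $A=eHe$, and $M=He$. Identify $Q(A)$ with
$\K=Q(\W_t)^\Gamma$ by Theorem \ref{thm:EG}. We have $\gr M=\Sym V$. By
Section \ref{sec:symbols}, $M_\K=M\otimes_A\K$ is a filtered
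$(H,\K)$-bimodule whose associated graded module is
\[
 E=\Sym V\otimes_{(\Sym V)^\Gamma}\gr\K.
\]
Note that $E$ does not depend on $c$. All non-zero homogeneous elements of
$\gr\K$ are invertible, so every graded $\gr\K$-module is free. The rank of
$E$ is $|\Gamma|$.

First we compare $M_\K$ with $Q(\W_t)$. For each irreducible representation
$\rho$ of $\Gamma$, choose homogeneous elements of
$\Hom_\Gamma(\rho,\Sym V)$ that form a basis of $\Hom_\Gamma(\rho,E)$ over
$\gr\K$. Lift them to elements $m_j\in\Hom_\Gamma(\rho,M)$. Their symbols
are independent. Hence the $m_j$ are independent over $\K$, and
\begin{equation}\label{eq:degree}
 \deg\sum_jm_jk_j=\max_j\,(\deg m_j+\deg k_j)\quad\text{for $k_j\in\K$}.
\end{equation}
The associated graded module of $\Hom_\Gamma(\rho,M)/\sum_jm_jA$ is finitely
generated and torsion. By Lemma \ref{lem:torsion}, the $m_j$ form a
$\K$-basis of $\Hom_\Gamma(\rho,M_\K)$. Make the same construction for
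$c=0$, with the same symbols, and match the two bases. By \eqref{eq:WK} and
\eqref{eq:degree} we obtain a filtered isomorphism
\[
 M_\K\cong Q(\W_t)
\]
of $(\C\Gamma,\K)$-bimodules which induces the identity on $E$. Both sides
have dimension $|\Gamma|$ over $\K$.

Second we identify $\End_\K Q(\W_t)$. Let $\psi=\sum_ga_gg$ be a non-zero
element of $Q(\W_t)\#\Gamma$, and let $n=\max_g\deg a_g$. Its action on
$Q(\W_t)$ raises degrees by at most $n$. The induced operator of degree $n$
on $E$ is $\sum_{\deg a_g=n}\bar a_gg$. It is non-zero, by the linear
independence of distinct field automorphisms. Hence the map
$Q(\W_t)\#\Gamma\to\End_\K Q(\W_t)$ is injective, and the degree and the
symbol of $\psi$ can be read off from its action. The map is bijective,
since both sides have dimension $|\Gamma|$ as left $Q(\W_t)$-spaces.

The action of $H$ on $M_\K$ now gives a homomorphism
$H\to Q(\W_t)\#\Gamma$ which is the identity on $\Gamma$. An element of $H$
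acts on $E$ through its symbol in $\Sym V\#\Gamma$. So the homomorphism
preserves degrees and symbols. It is therefore injective, and the image of
$v$ has the stated form.

Finally we show that $\End_\K M_\K$ is the ring of fractions of $H$. A
regular element of $H$ acts injectively on $M=He$, hence bijectively on
$M_\K$. Left multiplication by an element of $eH$ is a $\K$-linear form on
$M_\K$. These forms have no common non-trivial zero, because every non-zero
homogeneous element of $\Sym V$ divides a non-zero invariant. So we can
choose $l_1,\ldots,l_{|\Gamma|}\in eH$ that form a basis of the dual space
of $M_\K$. Let $\psi\in\End_\K M_\K$. By clearing denominators we find a
$\K$-basis $y_1,\ldots,y_{|\Gamma|}$ of $M_\K$ with $y_j\in M$ and
$\psi(y_j)\in M$. Then $h=\sum_jy_jl_j\in H$ is invertible on $M_\K$, and
$\psi h=\sum_j\psi(y_j)l_j$ belongs to $H$. Thus $\psi\in Hh^{-1}$.
\end{proof}

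\begin{remark}[comparison with Dunkl operators]
For a complex reflection group acting on $\mathfrak h\oplus\mathfrak h^*$,
the operators of \cite{Du,DO} give an embedding of the form in Theorem
\ref{thm:Dunkl}. Their denominators are the equations of the reflection
hyperplanes, which commute with each other. For a general $\Gamma$ our
operators depend on the choice of the terminalization, the sections, and
the lifts, and we do not obtain a closed formula for the coefficients
$a_g(v)$.
\end{remark}

\end{document}
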